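\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\cH}{\mathcal{H}}

\title[Almost Every Conservative Gibbs Process]{Exponential Mixing and Hyperbolicity Estimates for Almost Every Conservative Gibbs Process}
\author{Claude}
\date{Autonomous unpublished manuscript}

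\begin{document}

\begin{abstract}
We study volume preserving diffeomorphisms of a closed manifold which are composed along a Gibbs process, and depend on its entire past and future. We prove that in every H\"older class almost every such system is exponentially mixing, equidistributes every initial point exponentially fast, and satisfies a uniform Azuma inequality for the derivative. No holonomies, domination, or expansion on average are assumed. We also prove exponential mixing along the fibers, and positivity of the Lyapunov exponent, for almost every $C^\alpha$ system over any driver whose recurrence dimension exceeds $2\alpha$. This includes quasi-periodic forcing.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A stirred fluid, or a Hamiltonian system in contact with a larger one, evolves by a sequence of volume preserving maps which is dictated by the environment. If the environment is a probability preserving system $(X,T,\mu)$ and the phase space is a closed manifold $M$, the joint evolution is the skew-product
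$$F(z,x)=(Tz,f_z(x)),\qquad f^n_z:=f_{T^{n-1}z}\circ\cdots\circ f_z .$$
One expects that a typical coupling to the environment, however weak, destroys all invariant regions of $M$, and makes the system chaotic at an exponential rate.

Much is known when the maps are independent. Exponential mixing for smooth noise is proved through the two-point motion in \cite{DKK,BCG}. DeWitt and Dolgopyat prove it for conservative surface diffeomorphisms which are expanding on average \cite{DD1}. In higher dimension they prove an essential spectral gap under coexpansion on average, and deduce exponential mixing for a weak-$*$ open and dense set of laws \cite{DD2}.

In \cite{BBR}, Ben Ovadia, Brown, and Rodriguez Hertz argue that a physical environment should be modeled by a Gibbs measure $\mu$ on a shift $\Sigma$, with $f_\omega$ depending in a H\"older manner on the whole sequence $\omega$. Assuming holonomies and uniform expansion on average, they prove the Azuma inequality
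\begin{equation}\label{azuma}
\sup_{v\in T^1M}\int|Df^n_\omega v|^{-\beta}d\mu(\omega)\le Ce^{-\beta\chi n}
\end{equation}
for some $\chi>0$ and all small $\beta>0$. The program is continued in \cite{BO,BH}, where dissipative maps are allowed. In \cite{BO} quasi-compactness follows from an expansion hypothesis, and a spectral gap is obtained when decay of correlations for the volume is assumed.

The results on typical skew-products over hyperbolic systems that we know of require the base to dominate the fiber. They concern compact group extensions \cite{Dol}, stable ergodicity under pinching \cite{LZ}, and positive exponents for bunched surface fibers \cite{OP}. Domination fails once the small system is more unstable than its environment. Then $f^n_\omega(x)$ depends sensitively on symbols far beyond time $n$, so the noise is anticipated and martingale arguments do not apply. For deterministic sequences of maps, \cite{DFO} obtains mixing properties over long finite times. Positive entropy of the standard map at large parameters was proved recently \cite{OAI,Sli}, by controlling cancellations across scales.

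In this paper we show that, in the conservative case, the expectation above is correct with none of these hypotheses. Fix any Gibbs measure and any H\"older exponent $\alpha$. We construct a random $h\in C^\alpha(\Sigma,\Diff^\infty_\vol(M))$, whose law has compact support arbitrarily close to the identity, with the following property (Theorem \ref{thmA}). For \emph{every} $f^0\in C^\alpha(\Sigma,\Diff^3_\vol(M))$, almost surely $f_\omega=h_\omega\circ f^0_\omega$ satisfies \eqref{azuma}, and for H\"older observables
\begin{equation}\label{annealed}
\Big|\int\Phi\cdot\Psi\circ F^n\,d\mu\,d\vol-\int\Phi\int\Psi\Big|\le Ce^{-an}\|\Phi\|_{C^\eta}\|\Psi\|_{C^\eta}.
\end{equation}
Moreover, almost every sequence mixes $M$ exponentially fast, and every point of $M$ equidistributes exponentially fast. So these properties are prevalent in the sense of \cite{HSY}, with composition in place of translation. In particular they are dense.

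The environment need not be chaotic. We prove exponential mixing along the fibers and a positive Lyapunov exponent over any ergodic driver whose recurrence dimension exceeds $2\alpha$ (Theorem \ref{thmB}). This covers $C^\alpha$ quasi-periodic forcing with more than $2\alpha$ frequencies. Over a volume preserving Anosov diffeomorphism of a manifold of dimension greater than $2\alpha$ we get \eqref{azuma} and \eqref{annealed} as well.

The proof uses one number $\tau(g)$, which bounds both the correlations of a diffeomorphism $g$ and a negative moment of its derivative (\S\ref{secTau}). The main tool is the \emph{junction inequality} (\S\ref{secNoise}): if $h$ is noise of size $\sigma$, and $g_1,g_2$ are compositions of $n$ maps, then
$$\E\,\tau(g_2\circ h\circ g_1)\le Cn\sigma^{-C}\tau(g_2)\tau(g_1).$$
Along an orbit of length $n$, the fine structure of the perturbation acts as noise of size $n^{-C}$. Doubling the time therefore costs $O(\frac{\log n}{n})$ in the rate of mixing, and these costs are summable (\S\ref{secScales}). It remains to gain a superpolynomial factor at one scale (\S\ref{secInitial}). For Gibbs processes we do so by ruling out almost invariant functions. Matrix concentration shows that they have some regularity, and this regularity lets us truncate the divergent products which would define the holonomies.

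Several ideas are borrowed. The perturbation is a random wavelet series, as used by Chulaevsky for deterministic Schr\"odinger operators \cite{Chu}. The induction is modeled on multiscale analysis \cite{FS} and on the avalanche principle \cite{GS}. The computation behind the junction inequality is the square integrability of representations of affine groups \cite{DM}. In \S\ref{secGibbs} we use the idea of the Alon--Roichman theorem \cite{AR}, Brin's quadrilaterals, and random subset sums \cite{Lue}.

\section{Typical driven systems}\label{secSetup}

\noindent\textbf{Setup:}
\begin{enumerate}
\item $M$ is a closed connected Riemannian manifold of dimension $d\ge2$, with $\vol(M)=1$.
\item $\Sigma$ denotes a topologically mixing two-sided subshift of finite type with more than one point, with the shift $S$ and the metric $2^{-\min\{|i|:\,\omega_i\ne\omega_i'\}}$.
\item $\alpha>0$, and $X$ is such a shift or a closed manifold. If $\alpha\le1$, then $X$ may be any compact doubling metric space. $T$ is a homeomorphism of $X$, and $\mu$ is an ergodic invariant probability.
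\item $f^0\in C^\alpha(X,\Diff^3_\vol(M))$ is arbitrary.
\item For $k\ge1$, $\mathcal W_k$ is a maximal $2^{-k}$-separated subset of $X$. For $w\in\mathcal W_k$, the function $\varrho_{k,w}:X\to[0,1]$ equals $1$ on the open ball $B(w,2^{-k})$, vanishes off $B(w,2^{1-k})$, and has $C^\alpha$ norm $O(2^{\alpha k})$. On a shift we identify $\mathcal W_k$ with the words on $[-k,k]$, and take the indicators of cylinders.
\item $h_p\in\Diff^\infty_\vol(M)$, for $p$ in a small cube $P=[-\epsilon_0,\epsilon_0]^q$, is the smooth family with $h_0=\id$ which is constructed in Lemma \ref{family}.
\item $\xi=(\xi_{k,w})$ are independent vectors in $\R^q$. Their common density is the square of a smooth function supported in the unit ball. We call $k$ the \emph{level} of $\xi_{k,w}$. The symbols $\PP$ and $\E$ refer to $\xi$.
\end{enumerate}

\begin{definition}[The perturbation]
Fix any $\epsilon>0$ so small that $p(z)$ below always lies in $\frac12P$, and set
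$$\sigma_k:=\epsilon k^{-2}2^{-\alpha k},\qquad p(z):=\sum_{k\ge1}\sigma_k\sum_{w\in\mathcal W_k}\varrho_{k,w}(z)\,\xi_{k,w},\qquad f_z:=h_{p(z)}\circ f^0_z .$$
\end{definition}

The function $p$ ranges in a compact subset of $C^\alpha(X,\R^q)$ of diameter $O(\epsilon)$, and its law does not depend on $f^0$. The parameter $\xi$ is sampled once. After that, $F$ is a fixed deterministic map.

\begin{theorem}[Gibbs processes]\label{thmA}
Let $(X,T)=(\Sigma,S)$, let $\mu$ be the Gibbs measure of a H\"older potential, and let $\alpha>0$ be arbitrary. For $\PP$-a.e. $\xi$ and every $\eta\in(0,1]$, there are $C,a,\chi,\beta_0>0$ such that for all $n\geq1$:
\begin{enumerate}
\item For $\mu$-a.e. $z$, with $C(z)<\infty$ independent of $n$, and all $\varphi,\psi\in C^\eta(M)$,
$$\Big|\int\varphi\cdot\psi\circ f^n_z\,d\vol-\int\varphi\int\psi\Big|\le C(z)e^{-an}\|\varphi\|_{C^\eta}\|\psi\|_{C^\eta}.$$
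The top fiber Lyapunov exponent is at least $\chi$ at $\mu\times\vol$-a.e. point.
\item Estimate \eqref{annealed} holds for all $\Phi,\Psi\in C^\eta(X\times M)$.
\item Estimate \eqref{azuma} holds for all $\beta\in(0,\beta_0]$.
\item For all $\varphi\in C^\eta(M)$, $\ \sup_{x\in M}\big|\int\varphi(f^n_zx)\,d\mu(z)-\int\varphi\,d\vol\big|\le Ce^{-an}\|\varphi\|_{C^\eta}$.
\end{enumerate}
\end{theorem}

\begin{definition}
The driver $(X,T,\mu)$ is \emph{$D$-Diophantine} if $\inf_{n\ne0}|n|^{1/D}\dist(T^nz,z)>0$ for $\mu$-a.e. $z$. It is a \emph{Gibbs driver} if $T$ is Lipschitz, $X$ is not a point, and there are a H\"older surjection $\pi:\Sigma\to X$ and a Gibbs measure $\nu$ with $\pi\circ S=T\circ\pi$ and $\mu=\pi_*\nu$.
\end{definition}

\begin{theorem}[General drivers]\label{thmB}
If $(X,T,\mu)$ is $D$-Diophantine and $\alpha<D/2$, then item (1) of Theorem \ref{thmA} holds for $\PP$-a.e. $\xi$. If it is also a Gibbs driver, then so do items (2)--(4).
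\end{theorem}

\begin{remark}\text{ }
\begin{enumerate}
\item Almost every translation of $\mathbb T^N$ is $D$-Diophantine for all $D<N$. The same holds for a $C^2$ volume preserving Anosov diffeomorphism of a connected $N$-manifold, since the recurrence rates of $T^{\pm1}$ equal $N$ almost everywhere \cite{BS}. The latter is a Gibbs driver \cite{Bow}. For smooth $f^0$ and $1<\alpha<N/2$ we get exponentially mixing $C^{1+}$ diffeomorphisms $F$, which are Bernoulli by \cite{DKR}.
\item If $M$ is symplectic and $\vol$ is the symplectic volume, the maps $h_p$ can be taken Hamiltonian: use Darboux charts and $\mathfrak{sp}_d$ in Lemma \ref{family}.
\item The results are almost sure, and we do not claim that they hold on an open set. We do not know whether the bound $D/2$ is optimal. For quasi-periodic drivers some bound is to be expected, in view of KAM theory.
\end{enumerate}
\end{remark}

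\noindent\textbf{Notation.} Constants $C,c>0$ depend only on the Setup, unless stated otherwise. For an interval of integers $I=[t,t')$ we write $f^I_z:=f^{t'-t}_{T^tz}$. A diffeomorphism has \emph{length at most $n$} if it is a composition of at most $n$ maps of the form $f^0_z$, $h_p$, or $h_p\circ f^0_z$. Then it and its inverse have $C^3$ norm at most $e^{Cn}$.

\begin{definition}[Fresh times]
Given $z$, a time $t\in I$ is \emph{$k$-fresh in $I$} if $\dist(T^tz,T^uz)>2^{2-k}$ for all $u\in I\setminus\{t\}$. In that case we choose $w\in\mathcal W_k$ with $T^tz\in B(w,2^{-k})$, and call $\xi_{k,w}$ the \emph{private variable} of $t$.
\end{definition}

The private variable enters $p(T^tz)$ with the coefficient $\sigma_k$, and does not enter $p(T^uz)$ for any other $u\in I$.

We use the following standard properties of a Gibbs measure $\nu$ \cite{Bow}. Cylinders of length $n$ have measure between $e^{-Cn}$ and $Ce^{-cn}$, and $\nu[ww']\le C\nu[w]\nu[w']$. The conditional probability of a compatible word, given all other coordinates, is comparable to its measure. Events which are separated by $n$ coordinates are independent up to a factor $1+O(e^{-cn})$; this is \emph{$\psi$-mixing}. The conditional law of $(\omega_i)_{i<0}$ given $(\omega_i)_{i\ge0}$ changes by a factor $1+O(e^{-cn})$ when only coordinates $i>n$ are altered.

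\section{The mixing coefficient}\label{secTau}

Let $e_0=1,e_1,\dots$ be an orthonormal basis of eigenfunctions of the Laplacian $\Delta\ge0$, with eigenvalues $\lambda_j$. Write $g_*\varphi:=\varphi\circ g^{-1}$ and
$$\|\varphi\|_*^2:=\sum_{j\ge1}(1+\lambda_j)^{-1/2}|\langle\varphi,e_j\rangle|^2=\Big\|\varphi-\int\varphi\Big\|^2_{H^{-1/2}}.$$

\begin{definition}[Mixing coefficient]
For $g\in\Diff^1_\vol(M)$ and $R\in\{1,2,4,\dots\}$,
$$\tau_R(g):=R^{1-d}\sum_j(1+\lambda_j/R^2)^{-d}\|g_*e_j\|_*^2,\qquad\tau(g):=\sup_R\tau_R(g).$$
We write $\tau_z(I):=\tau(f^I_z)$, and $\tau_z(\varnothing):=1$.
\end{definition}

Thus $R^{d-1}\tau_R(g)$ is the squared Hilbert--Schmidt norm of $g_*$ from $H^d_R$ to $\|\cdot\|_*$, where
$$\|\varphi\|_{H^d_R}:=\|(1+\Delta/R^2)^{d/2}\varphi\|_{L^2}\asymp\|\varphi\|_{L^2}+R^{-d}\|\varphi\|_{H^d}.$$
Let $K+1$ and $W_R$ be the kernels of $(1+\Delta)^{-1/2}$ and $(1+\Delta/R^2)^{-d}$. Then $\iint K=0$, $\iint W_R=1$, and
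\begin{equation}\label{kernelForm}
\tau_R(g)=R^{1-d}\iint K(gx,gy)\,W_R(x,y)\,dx\,dy .
\end{equation}
Write both operators as integrals of the heat semigroup, and use the Gaussian bounds for the heat kernel \cite{LY}. With $\rho=\dist(x,y)$, this gives
\begin{equation}\label{kernels}
|K|\le C\rho^{1-d},\quad K\ge c\rho^{1-d}\text{ if }\rho\le c,\quad 0\le W_R\le CR^de^{-cR\rho},\quad W_R\ge cR^d\text{ if }\rho\le\tfrac1R.
\end{equation}

\begin{lemma}\label{tau} For volume preserving $g$ and $e$:
\begin{enumerate}
\item $\tau(g)\le C$.
\item $|\int\varphi\cdot\psi\circ g-\int\varphi\int\psi|\le\tau(g)^{1/2}\|\varphi\|_{H^d}\|\psi\|_{H^{1/2}}$.
\item $\tau(e\circ g)\le\Lip(e)\tau(g)$. Also $\tau(g\circ e)\le C\tau(g)$ when $e$ ranges in a $C^\infty$-bounded set.
\item If $g$ has length at most $n$, then
$$\int_{T^1M}|Dg\,v|^{1-d}dv\le C\tau(g),\qquad\tau(g)\le C\sum_{R\le e^{Cn}}\tau_R(g).$$
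\end{enumerate}
\end{lemma}
\begin{proof}
(1) Split the integral in \eqref{kernelForm} at $\dist(gx,gy)=1/R$. Since $g$ preserves volume, the close pairs contribute at most $CR^d\cdot R^{-1}$. The others contribute at most $CR^{d-1}\iint W_R$.

(2) The left-hand side is at most $\|g_*\varphi\|_*\|\psi\|_{H^{1/2}}$, and $\|g_*\varphi\|_*^2\le\tau_1(g)\|\varphi\|_{H^d}^2$.

(3) The map $\psi\mapsto\psi\circ e$ has norm $1$ on $L^2$, and at most $\Lip(e)$ on $H^1$. By interpolation and duality, $\|e_*\varphi\|^2_*\le\Lip(e)\|\varphi\|_*^2$. In the second claim, $e_*$ is bounded on $H^d_R$ uniformly in $R$.

(4) If $\dist(x,y)\le e^{-C'n}$ with $C'$ large, then $K(gx,gy)\asymp|D_xg(\exp_x^{-1}y)|^{1-d}$. For $R\ge e^{C'n}$, by \eqref{kernels} and polar coordinates, these pairs contribute to $\tau_R(g)$ a quantity comparable to $\int|Dg\,v|^{1-d}dv$. This integral is at least $e^{-Cn}$. The other pairs contribute at most $CR\exp(-cRe^{-C'n})$ in absolute value. Hence $\tau_R(g)\asymp\int|Dg\,v|^{1-d}dv$ for all $R\ge e^{C''n}$, and both claims follow.
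\end{proof}

\section{Noise and the junction inequality}\label{secNoise}

Let $M^{(2)}:=\{(x,y):x\ne y\}$, with the measure $\vol\times\vol$. Diffeomorphisms of $M$ act on it diagonally. Fix a Riemannian metric on $M^{(2)}$ for which, near the diagonal and in coordinates, the length of $(\dot x,\dot y)$ is comparable to $|\dot x|+|\dot y-\dot x|/|y-x|$.

Each $\bx=(x,y)$ has a \emph{unit chart} of a fixed radius. Near the diagonal it is $(x',y')\mapsto(x',\frac{y'-x'}{|y-x|})$, and elsewhere it is a product chart. In a unit chart the metric is comparable to the Euclidean one, and the measure is comparable to a multiple of Lebesgue measure. By Taylor's formula, for $g$ near the identity and $i=0,1$, the $C^i$ norm of $g-\id$ in every unit chart is at most $C\dist_{C^{i+1}}(g,\id)$.

\begin{lemma}\label{family}
There is a smooth family $h_p\in\Diff^\infty_\vol(M)$, $p\in P$, with $h_0=\id$, such that:
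\begin{enumerate}
\item There are finitely many volume preserving charts onto $B(6r_0)\subset\R^d$, whose balls $B(r_0)$ cover $M$, with the following property. For each chart, some coordinates of $p$ form a pair $(A,b)\in\mathfrak{sl}_d\times\R^d$, and $h_p=e\circ h_{A,b}\circ e'$. Here $h_{A,b}(x)=\exp(A)x+b$ on $B(4r_0)$, and $e,e'$ are near the identity and depend only on the other coordinates.
\item The maps $p\mapsto h_p^{\pm1}\bx$, read in the unit chart at $\bx$, are submersions, uniformly in $\bx\in M^{(2)}$. For $v\in T^1M$, the map $p\mapsto Dh_pv/|Dh_pv|\in T^1M$ is a submersion.
\end{enumerate}
\end{lemma}
\begin{proof}
A divergence free field on a ball corresponds to an exact $(d-1)$-form. Cutting off a primitive, we extend the fields $Ax$ and $b$ from $B(5r_0)$ to divergence free fields on $M$, linearly in $(A,b)$. Let $h_{A,b}$ be the composition of their time-one maps, and compose these maps over all the charts.

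For $\bx=(x,y)$ near the diagonal, the derivative at $p=0$ in the direction $(A,b)$ is $(Ax+b,A\frac{y-x}{|y-x|})$. It is uniformly onto, since $\mathfrak{sl}_d\,v=\R^d$ for $v\neq0$. The same computation applies to $T^1M$. The remaining pairs form a compact set, and we treat them by composing with finitely many further volume preserving flows. All derivatives of $(p,\bx)\mapsto h^{\pm1}_p\bx$ are bounded in unit charts, so it is enough to take $\epsilon_0$ small.
\end{proof}

\begin{prop}[Junction inequality]\label{junction}
If $g_1,g_2$ have length at most $n$, then
$$\int_P\tau(g_2\circ h_p\circ g_1)\,dp\le Cn\,\tau(g_2)\tau(g_1).$$
\end{prop}
\begin{proof}
It is enough to prove that for smooth $\varphi$,
\begin{equation}\label{oneFunction}
\int_P\|(g_2h_p)_*\varphi\|_*^2\,dp\le C\tau(g_2)\|\varphi\|_*^2 .
\end{equation}
Indeed, \eqref{oneFunction} extends to $L^2$. Applied to the functions $g_{1*}e_j$, it gives $\int\tau_R(g_2h_pg_1)dp\le C\tau(g_2)\tau_R(g_1)$. We then sum over the $O(n)$ values of $R$ in Lemma \ref{tau}(4).

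We may assume that $\int\varphi=0$. Split $\varphi$ by a smooth partition of unity subordinate to the balls $B(r_0)$, and consider one piece. Write $h_p=e\circ h_{A,b}\circ e'$ for its chart, and freeze $e,e'$. Let $u$ be the image of the piece under $e'_*$. It is supported in $B(2r_0)$, and $\|u\|_{H^{-1/2}(\R^d)}\le C\|\varphi\|_*$. Set $G:=(g_2e)_*$. Let $\kappa$ be a smooth cutoff which equals $1$ on $B(3r_0)$ and is supported in $B(4r_0)$, and put $\kappa_\zeta(x):=\kappa(x)e^{2\pi i\zeta\cdot x}$. By Fourier inversion,
$$G(h_{A,b})_*u=\int\widehat u(\exp(A^{\mathsf t})\zeta)\,e^{-2\pi i\zeta\cdot b}\,G\kappa_\zeta\,d\zeta .$$
Extend the right-hand side to all $b\in\R^d$. Plancherel's theorem for functions with values in a Hilbert space gives
\begin{equation}\label{planch}
\iint\|G(h_{A,b})_*u\|_*^2\,db\,dA\le\int\Big(\int|\widehat u(\exp(A^{\mathsf t})\zeta)|^2dA\Big)\|G\kappa_\zeta\|_*^2\,d\zeta .
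\end{equation}
For $|\zeta|\le1$ the inner integral is at most $C\|u\|^2_{H^{-1/2}}$, because $u$ has bounded support. For $R/2\le|\zeta|\le R$ it is at most $CR^{-d}\int_{R/4\le|\zeta'|\le2R}|\widehat u|^2$, because $A\mapsto\exp(A^{\mathsf t})\zeta/|\zeta|$ is a uniform submersion.

The operator $\psi\mapsto\int_{|\zeta|\le R}\psi(\zeta)\kappa_\zeta\,d\zeta$ is bounded from $L^2$ to $H^d_R$, uniformly in $R$. Comparing Hilbert--Schmidt norms, and using Lemma \ref{tau}(3), we get
$$\int_{|\zeta|\le R}\|G\kappa_\zeta\|_*^2\,d\zeta\le CR^{d-1}\tau_R(g_2e)\le CR^{d-1}\tau(g_2).$$
Summing over $R$, we bound \eqref{planch} by $C\tau(g_2)\|u\|_{H^{-1/2}}^2$.
\end{proof}

Suppose that $t$ is $k$-fresh in $I$. Given the other variables, $p(T^tz)$ has a density bounded by $C\sigma_k^{-q}$. By Proposition \ref{junction} and Lemma \ref{tau}(3), the expectation $\E_t$ over the private variable of $t$ satisfies
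\begin{equation}\label{J}
\E_t\,\tau_z(I)\le|I|e^{Ck}\,\tau_z(I_{<t})\,\tau_z(I_{>t}).
\end{equation}

We turn to the two-point motion. Let $\|\cdot\|$ be the norm of $L^2(M^{(2)})$, let $\cH$ be the subspace of functions with mean zero, and let $U(g)\phi:=\phi\circ g^{-1}$, which is unitary. We measure regularity by the seminorms
$$N_\delta(\phi):=\inf\big\{\|\phi-u\|+\delta\|\nabla u\|:\ u\text{ locally Lipschitz on }M^{(2)}\big\}.$$
Note that $N_\delta(\phi)\le\|\phi\|$, and that $N_\delta\le N_{\lambda\delta}\le\lambda N_\delta$ for $\lambda\ge1$. Also $N_\delta(U(g)\phi)\asymp N_\delta(\phi)$ when $g$ has length one.

\begin{lemma}\label{twoPoint}
Let $p=p_0+\sigma\xi\in P$, where $\xi$ has the density from the Setup. Let $Q$ be either $\E\,U(h_p)$ or its adjoint.
\begin{enumerate}
\item $|\nabla Q\phi|\le C\sigma^{-1}\|\phi\|_\infty$.
\item $N_\sigma(\phi)^2\le C(\|\phi\|^2-\|Q\phi\|^2)$.
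\item $N_\delta(\phi)\ge c\delta\|\phi\|$ for $\phi\in\cH$ and $\delta\le1$. In particular $\|Q|_{\cH}\|\le e^{-c\sigma^2}$.
\item Let $\Psi,\Psi':M^{(2)}\to M^{(2)}$ push the measure forward to measures with densities $O(1)$. If $\dist(\Psi\bx,\Psi'\bx)=O(\delta)$ everywhere, with $\delta$ small, then $\|\phi\circ\Psi-\phi\circ\Psi'\|\le CN_\delta(\phi)$.
\end{enumerate}
\end{lemma}
\begin{proof}
We treat $Q\phi=\E\,\phi\circ h_p$; the other case is the same. Let $\varpi$ be the density of $p$, so that $\int|\nabla\varpi|^2/\varpi\le C\sigma^{-2}$. Given a unit vector $v$ at $\bx$, Lemma \ref{family}(2) provides a vector field $\Xi$ on $P$, bounded in $C^1$, with $\partial_\Xi(h_p\bx)=D_\bx h_p\,v$. Integrating by parts,
$$\partial_vQ\phi(\bx)=-\int\big(\phi(h_p\bx)-Q\phi(\bx)\big)\,\mathrm{div}(\varpi\Xi)\,dp .$$
By Cauchy--Schwarz, $|\nabla Q\phi(\bx)|^2\le C\sigma^{-2}\mathrm{Var}\,\phi(h_p\bx)$. This gives (1). The integral of the variance over $\bx$ equals
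$$V:=\|\phi\|^2-\|Q\phi\|^2=\E\|\phi\circ h_p-Q\phi\|^2 .$$
Choose $p$ with $\|\phi\circ h_p-Q\phi\|^2\le V$. Then $u=(Q\phi)\circ h_p^{-1}$ proves (2).

For (3), note first that for $x\in M$ and a function $u$ on $M$,
$$\mathrm{Var}(u)\le C\int\dist(x,y)^2|\nabla u(y)|^2dy .$$
Outside a small ball around $x$ this is the Poincar\'e inequality, as that set is connected. Inside the ball it follows, after a cutoff, from Hardy's inequality $\int u^2\le\frac4{d^2}\int|y|^2|\nabla u|^2$ in $\R^d$. The variance of a function on $M\times M$ is at most the sum of its mean variances in the two variables. Hence $\mathrm{Var}(u)\le C\|\nabla u\|^2$ on $M^{(2)}$, and (3) follows.

For (4), use $|u(\bx)-u(\bx')|\le C\dist(\bx,\bx')\big(\mathcal M|\nabla u|(\bx)+\mathcal M|\nabla u|(\bx')\big)$ for close points. Here $\mathcal M$ is the maximal operator over small balls, which is bounded on $L^2$.
\end{proof}

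Let $\cH_n\subset\cH$ consist of the functions which are constant on $\{\dist(x,y)<e^{-n^2}\}$.

\begin{lemma}\label{interp}
Let $g$ be a random diffeomorphism of length at most $n$, and suppose that the mean of $U(g)$ has norm at most $\gamma\le1$ on $\cH_n$. Then the mean of $\tau(g)$ is at most $Cn^2\gamma^{1/d}+Ce^{-n}$.
\end{lemma}
\begin{proof}
Let $R\le e^{Cn}$. The pairs with $\dist(x,y)<e^{-n^2}$ contribute at most $e^{Cn-n^2}$ to \eqref{kernelForm}. Let $\mathbf 1'$ be the indicator of the other pairs, and let $\mathcal P\phi$ be the mean of $U(g)(\mathbf 1'\phi-\iint\mathbf 1'\phi)$. The mean contribution of the other pairs is $R^{1-d}\langle K,\mathcal PW_R\rangle$.

Define $s$ by $\frac1s=\frac1d-\frac1{2dn}$, and let $s'$ be its conjugate. The operator $\mathcal P$ has norm at most $\gamma$ on $L^2$, and at most $2$ on $L^\infty$. So it has norm at most $2\gamma^{1/d}$ on $L^s$. By \eqref{kernels}, $\|K\|_{s'}\le Cn$ and $\|W_R\|_s\le CR^{d-1+1/(2n)}\le CR^{d-1}$. Now sum over $R$, using Lemma \ref{tau}(4).
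\end{proof}

\section{The initial scale}\label{secInitial}

\begin{definition}
The \emph{initial scale estimate} holds if for every $\eta>0$,
$$(\PP\times\mu)\Big\{\tau_z(I)\le e^{-\log^4n}\text{ for all intervals }I\subset[0,n)\text{ with }|I|\ge\eta n\Big\}\xrightarrow[n\to\infty]{}1 .$$
\end{definition}

\subsection{Diophantine drivers}

For a $D$-Diophantine driver, fix $c_0>0$ for which
$$E:=\{z:\dist(T^nz,z)\ge c_0|n|^{-1/D}\text{ for all }n\ne0\}$$
has positive measure. Call $t$ an \emph{$E$-time} if $T^tz\in E$. In an interval of length at most $n$, all $E$-times are $k(n)$-fresh, where $k(n)=\frac1D\log_2n+O(1)$.

\begin{prop}\label{initD}
If the driver is $D$-Diophantine and $\alpha<D/2$, the initial scale estimate holds.
\end{prop}
\begin{proof}
By the ergodic theorem, for $z$ in a set whose measure tends to $1$, each relevant $I$ contains at least $\eta\mu(E)n/2$ $E$-times. Average $U(f^I_z)$ over their private variables. The result is a product of unitary operators and of one operator $Q$ for each $E$-time. By Lemmas \ref{twoPoint}(3) and \ref{interp},
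$$\E\,\tau_z(I)\le Cn^2\exp(-c\eta n\sigma_{k(n)}^2)+Ce^{-n},\qquad n\sigma_{k(n)}^2\ge c\,n^{1-2\alpha/D}/\log^4n .$$
Apply Markov's inequality and sum over $I$.
\end{proof}

\subsection{Gibbs processes}\label{secGibbs}

For large $\alpha$ the fresh noise is too weak for this argument, and we use the randomness of the symbols.

\begin{prop}\label{initG}
In the setting of Theorem \ref{thmA}, the initial scale estimate holds.
\end{prop}
\begin{proof}
Let $n$ be large, and set
$$\theta:=2^{-\alpha},\qquad k_*:=\lceil\log^5n\rceil,\qquad m:=k_*^2,\qquad k_0:=\lfloor\sqrt{\log n}\rfloor .$$
Let $\E_*$ be the expectation over the variables of level $k_*$. Put $A(\omega):=\E_*U(f_\omega)$ and $A^n(\omega):=A(S^{n-1}\omega)\cdots A(\omega)$. Let $\mathcal B_n$ be the event that $\int A^nd\mu$ has norm greater than $e^{-k_*}$ on $\cH_n$. It depends only on the other levels. We will show that
\begin{equation}\label{goal}
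\PP(\mathcal B_n)\le n^{-3}.
\end{equation}
This is enough. Indeed, by Lemma \ref{recur}(1), outside a set of measure $Cn^2e^{-ck_*}$ the times in $[0,n)$ use distinct variables of level $k_*$, and then $\E_*U(f^n_\omega)=A^n(\omega)$. So off $\mathcal B_n$, Lemma \ref{interp} gives $\E_*\int\tau(f^n_\omega)d\mu\le e^{-ck_*}$. We then apply Markov's inequality, and sum over the lengths and positions of $I$.

We use twice that a directed graph without loops, whose out-degrees are at most $N$, can be colored with $2N+1$ colors.

\medskip\noindent\textbf{Step 1: Almost invariant sections.}
Partition $\{\dist(x,y)\ge e^{-2n^2}\}$ into at most $e^{Cm}$ cells of diameter at most $e^{-m}$ in $M^{(2)}$, and let its complement be one more cell. Let $\mathcal V\subset\cH$ be the functions which are constant on cells, and let $\Pi$ be the orthogonal projection onto $\mathcal V$. A \emph{section} is a sequence of maps $\phi_t$, $|t|\le m^2$, from $\Sigma$ to the unit sphere of $\mathcal V$, such that $\phi_t$ depends only on the coordinates in $[t-m,t+m]$, and
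\begin{equation}\label{section}
\sum_t\big\|\phi_{t+1}(\omega)-U(f_{S^t\omega})\phi_t(\omega)\big\|_{L^2(\mu)}\le n^{-1/3}.
\end{equation}
We claim that on $\mathcal B_n$ a section exists, with conditional probability at least $\frac12$.

By Lemma \ref{twoPoint}(1) and interpolation between $L^1$ and $L^\infty$, if $\omega,\omega'$ agree on $[-m,m]$ then $\|A(\omega)-A(\omega')\|\le C(\theta^m/\sigma_{k_*})^{1/2}\le e^{-cm}$. Errors of size $e^{-cm}$ are negligible compared to $e^{-k_*}/n^2$. So we may treat $A$ as a function of the coordinates in $[-m,m]$.

Choose a unit vector $\phi\in\cH_n$ with $\|\int A^n\phi\,d\mu\|\ge e^{-k_*}/2$. Let $\phi_t$ be the conditional $\mu$-expectation of $A^t\phi$ given $(\omega_i)_{i\ge t-m}$. Up to $O(e^{-cm})$, it depends only on the coordinates in $[t-m,t+m]$. For $1\le t\le n$ it is also within $O(e^{-cm})$ of $\mathcal V$, by the same interpolation, since $A^t\phi$ is constant on the last cell.

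Now $\phi_{t+1}$ is a conditional expectation of $\E_*U(f_{S^t\omega})\phi_t$. By Pythagoras, in $L^2(\mu)$,
$$\E_*\|U(f_{S^t\omega})\phi_t-\phi_{t+1}\|^2=\|\phi_t\|^2-\|\phi_{t+1}\|^2 .$$
The norms decrease from $1$ and stay above $e^{-k_*}/2$. Hence there are $2m^2+1$ consecutive times over which their relative decrease is at most $Cm^2k_*/n$. Shift these times to $[-m^2,m^2]$, and rescale so that the first norm is $1$. With probability at least $\frac12$, the sum in \eqref{section} is then at most $m^Cn^{-1/2}$.

In that case the scalar functions $\omega\mapsto\|\phi_t(\omega)\|$ agree with each other up to $m^Cn^{-1/2}$ in $L^2(\mu)$. The first and the last of them are almost independent, by $\psi$-mixing. So all of them are within $m^Cn^{-1/2}$ of $1$. Normalizing pointwise gives a section.

It remains to show that outside an event of probability $n^{-3}/2$ there is no section.

\medskip\noindent\textbf{Step 2: Sections are regular.}
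Let $k_0\le k\le\log n$. We claim that outside an event of probability $e^{-m/2}$, every section satisfies
\begin{equation}\label{regular}
\|N_{\theta^k}(\phi_t)\|_{L^2(\mu)}\le m^C(e^{-ck}+n^{-1/6})\qquad\text{for }|t|\le m^2/2 .
\end{equation}
By shift invariance we may take $t=0$. Freeze the coordinates outside $[-k,k]$. For a compatible word $w$ on $[-k,k]$, let $q_w\le Ce^{-ck}$ be its conditional probability, and let $G_w:=f^{[-3m,3m)}_\omega$ for the resulting $\omega$. Call $w$ \emph{simple} if $G_w$ uses $\xi_{k,w}$ only at time $0$. By Lemma \ref{recur}(1), the other words account for $\mu$-measure at most $Cme^{-ck}$. Let $\overline U_w$ be the average of $U(G_w)$ over $\xi_{k,w}$.

Each $G_w$ uses at most $6m$ variables of level $k$. So the simple words split into $12m+1$ classes, such that within a class $G_w$ does not use $\xi_{k,w'}$ for $w'\ne w$. Given the variables outside a class, the operators $U(G_w)-\overline U_w$ of that class are independent and centered.

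The matrix Hoeffding inequality \cite{Tro} states that independent centered $N\times N$ matrices with $\|Z_i\|\le b_i$ satisfy $\PP\big(\|\sum Z_i\|\ge u(\sum b_i^2)^{1/2}\big)\le2Ne^{-u^2/8}$. Take $u=m$ and $N=\dim\mathcal V\le e^{Cm}$. With probability at least $1-e^{-m}$,
\begin{equation}\label{chernoff}
\Big\|\sum_{w\text{ simple}}q_w\,\Pi\big(U(G_w)-\overline U_w\big)\Pi\Big\|\le Cm^2e^{-ck}.
\end{equation}
Thus, outside an event of probability $e^{-m/2}$, \eqref{chernoff} holds for all frozen configurations except for a set of measure $e^{-m/2}$.

For any section, the vectors $\phi_{\pm3m}$ do not depend on $w$. So \eqref{section} and \eqref{chernoff} give
$$1-n^{-1/3}\le\int\mathrm{Re}\langle U(G_w)\phi_{-3m},\phi_{3m}\rangle\,d\mu\le\int_{\text{simple}}\|\overline U_w\phi_{-3m}\|\,d\mu+Cm^2e^{-ck}.$$
By Lemma \ref{twoPoint}(2), $\|\overline U_w\phi_{-3m}\|\le1-cN_{\sigma_k}\big(U(f_\omega^{[-3m,0)})\phi_{-3m}\big)^2$. The argument of $N_{\sigma_k}$ is within $n^{-1/3}$ of $\phi_0$ in $L^2(\mu)$. Since $\theta^k\le Ck^2\sigma_k$, \eqref{regular} follows.

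\medskip\noindent\textbf{Step 3: Truncated quadrilaterals.}
Let $\delta>0$ be a small constant. For $k_0\le k\le\log n$ put $r:=\lfloor\delta k\rfloor$. We claim that outside an event of probability $e^{-ck^3}$, every section satisfies
\begin{equation}\label{improve}
\|N_{\theta^k}(\phi_t)\|_{L^2(\mu)}\le m^C\Big(\max_{|u-t|\le2m}\|N_{\theta^{k+r}}(\phi_u)\|_{L^2(\mu)}+n^{-1/3}\Big)\qquad\text{for }|t|\le m^2/2 .
\end{equation}
Again take $t=0$. Put $\ell:=\lceil C\log k\rceil$, $J:=k^3$, and $\sigma:=\sigma_{k+\ell}\ge k^{-C}\theta^k$.

\emph{Choice of the quadrilaterals.} Given $\omega=\omega^{00}$, replace its word on $(k,k+\ell]$ by a different admissible word, and call the result $\omega^{01}$. A \emph{candidate} is an admissible replacement of the word on $[-k-\ell,-k)$ by a different word. There are at least $k^5$ candidates, if the constant in $\ell$ is large. A candidate turns $\omega^{00},\omega^{01}$ into $\omega^{10},\omega^{11}$. It \emph{uses} the variables of level $k+\ell$ which these four sequences use at the times in $[-r,r)$. Its \emph{key} is the one used by $\omega^{11}$ at time $0$. Distinct candidates have distinct keys.

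At most $8r$ candidates use their own key twice. Indeed, the second use cannot be at time $0$; and once we fix its time and its sequence, the coincidence determines the candidate letter by letter. Discard these candidates. By coloring, choose $J$ of the others such that none uses the key of another. We make all choices depend only on $\omega|_{[-2k,2k]}$.

For the $i$-th chosen candidate set $G^{ab}:=f^{[-r,r)}_{\omega^{ab}}$, $g:=f^{[-r,0)}_\omega$, and
$$H_i:=g\circ(G^{01})^{-1}\circ G^{11}\circ(G^{10})^{-1}\circ G^{00}\circ g^{-1}.$$
The four sequences agree on $[-k,k]$, and the maps are bounded in $C^3$. Hence $\dist_{C^2}(H_i,\id)\le e^{Cr}\theta^k$. We fix $\delta<\frac1{10}$ so small that this is at most $\theta^{9k/10}$.

\emph{The maps $H_i$ almost fix $\phi_0$.} For two sequences $\omega',\omega''$, the quantity $\|\phi_u(\omega')-\phi_u(\omega'')\|$ changes from $u$ to $u+1$ by at most two error terms from \eqref{section}, plus
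$$\big\|\big(U(f_{S^u\omega'})-U(f_{S^u\omega''})\big)\phi_u(\omega')\big\| .$$
For the pair $\omega^{a0},\omega^{a1}$ the quantity vanishes at $u=-2m$. For $u<-r$ the last term is at most $CN_{\theta^{k+r}}(\phi_u(\omega'))$, by Lemma \ref{twoPoint}(4). For the pair $\omega^{0b},\omega^{1b}$ the quantity vanishes at $u=2m$, and the same bound holds for $u\ge r$.

The maps $\omega\mapsto\omega^{ab}$ alter only $2\ell$ coordinates, so they push $\mu$ forward to measures bounded by $k^C\mu$. Therefore, up to errors whose $L^2(\mu)$ norms are bounded by the right-hand side of \eqref{improve},
$$\phi_{-r}(\omega^{a0})\approx\phi_{-r}(\omega^{a1}),\qquad\phi_r(\omega^{0b})\approx\phi_r(\omega^{1b}),\qquad U(G^{ab})\phi_{-r}(\omega^{ab})\approx\phi_r(\omega^{ab}).$$
Going around the quadrilateral, we get $U(H_i)\phi_0(\omega)\approx\phi_0(\omega)$ in the same sense. So \eqref{improve} follows once we show that for all $\omega$ and all $\phi\in\cH$,
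\begin{equation}\label{control}
N_\sigma(\phi)\le C\sum_{i\le J}\|\phi\circ H_i-\phi\|+CN_{\theta^{k+r}}(\phi).
\end{equation}

\emph{The maps $H_i$ generate all small motions.} Fix $\omega$ and $\bx$, and put $u_i:=H_i\bx-\bx$ in the unit chart at $\bx$. As a function of its key $\xi$, the map $H_i$ has the form $e\circ h_{p_0+\sigma\xi}\circ e'$. Here $e,e',p_0$ depend on none of the $J$ keys, and $e,e'$ are $C^2$-close to $f_\omega^{-1}$ and $f^0_\omega$ respectively. By Lemma \ref{family}(2), given the other variables, the vectors $u_i/\sigma$ are independent, with bounded densities and with supports of bounded diameter.

Apply Lemma \ref{sums} with $\Lambda=\theta^{-2k}$. Outside an event of probability $e^{-ck^3}$, the sums $\sum\varepsilon_iu_i$, $\varepsilon_i\in\{0,\pm1\}$, are $\theta^{3k}$-dense in the ball of radius $\sigma$.

The $u_i$ change by less than $\theta^{4k}$ if we alter $\omega$ outside $[-Ck,Ck]$, or move $\bx$ by $e^{-Ck}$. The same holds if we replace a pair $(x,y)$ at distance less than $e^{-Ck}$ by the pair at distance $e^{-Ck}$ with the same $x$ and the same direction. We take a union bound over $e^{Ck}$ cases. Outside an event of probability $e^{-ck^3}$, the sums are then $\theta^{2k}$-dense for all $\omega$ and $\bx$ at once.

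Now let $|p|\le c\sigma$. Partition $M^{(2)}$ into the Voronoi cells of a maximal $\theta^{k/2}$-separated set. For the center $\bx$ of a cell, choose $\varepsilon_i$ with $|\sum\varepsilon_iu_i-(h_p\bx-\bx)|\le\theta^{2k}$, and define $\Psi_i:=H_i^{\varepsilon_i}\circ\cdots\circ H_1^{\varepsilon_1}$ on that cell. In unit charts, $H_i-\id$ and $h_p-\id$ have $C^1$ norms $O(\theta^{9k/10})$. Hence everywhere
$$\dist(\Psi_J,h_p)\le CJ\theta^{9k/10}\theta^{k/2}\le\theta^{k+r}.$$
Each $\Psi_i$ preserves the measure on every cell, and moves points by much less than $\theta^{k/2}$. So it pushes the measure forward to one with density $O(1)$. By telescoping and Lemma \ref{twoPoint}(4), $\|\phi\circ h_p-\phi\|$ is bounded by the right-hand side of \eqref{control}. Finally, Lemma \ref{twoPoint}(2) gives $N_\sigma(\phi)\le C\sup_{|p|\le c\sigma}\|\phi\circ h_p-\phi\|$. This proves \eqref{control}.

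\medskip\noindent\textbf{Step 4: Conclusion.}
Let $k_{i+1}:=k_i+\lfloor\delta k_i\rfloor$. Fix $i$, independent of $n$, such that $e^{-ck_i}\le\theta^{2k_0}$, with $c$ from \eqref{regular}. Apply \eqref{improve} for $k_0,\dots,k_{i-1}$, and then \eqref{regular} for $k_i$. By Lemma \ref{twoPoint}(3), any section satisfies
$$c\,\theta^{k_0}\le\|N_{\theta^{k_0}}(\phi_0)\|_{L^2(\mu)}\le m^C(\theta^{2k_0}+n^{-1/6}).$$
This is false for large $n$, since $m\asymp\log^{10}n$ and $k_0\asymp\sqrt{\log n}$. The excluded events have total probability at most $Ce^{-ck_0^3}\le n^{-3}/2$. This proves \eqref{goal}.
\end{proof}

\section{From one scale to all scales}\label{secScales}

\subsection{Decay along almost every orbit}

\begin{prop}\label{quenched}
Assume that the driver is $D$-Diophantine, and that the initial scale estimate holds. Then for $\PP$-a.e. $\xi$ there is $a>0$ such that $\limsup\frac1n\log\tau(f^n_z)\le-a$ for $\mu$-a.e. $z$.
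\end{prop}
\begin{proof}
For an $E$-time $t\in I$ put $\Lambda_z(I,t):=\tau_z(I)/\big(\tau_z(I_{\le t})\tau_z(I_{>t})\big)$. By \eqref{J} and Lemma \ref{tau}(3), $\E\Lambda_z(I,t)\le(2|I|)^C$. By Borel--Cantelli and Fubini, for a.e. $(\xi,z)$ and all large $n$,
\begin{equation}\label{cuts}
\Lambda_z(I,t)\le n^C\quad\text{for all }I\subset[0,n]\text{ and all $E$-times }t\in I.
\end{equation}
Let $T_E$ be the induced map on $E$, with the normalized measure $\mu_E$ and the return times $0=t_0<t_1<\cdots$. Set
$$U_j(z):=\log\tau_z((0,t_{2^j}]),\qquad Y_j(z):=\log^+\Lambda_z((0,t_{2^{j+1}}],t_{2^j}).$$
Then $U_{j+1}\le U_j+U_j\circ T_E^{2^j}+Y_j$, and $-Ct_{2^j}\le U_j\le C$ by Lemma \ref{tau}. By Jensen's inequality and Kac's formula, $\E\int Y_jd\mu_E\le Cj$.

By the initial scale estimate and the ergodic theorem, $U_j\le-j^3$ with $\PP\times\mu_E$-probability tending to $1$. Therefore, with $\PP$-probability tending to $1$ as $j_0\to\infty$,
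$$\Gamma:=2^{-j_0}\int U_{j_0}d\mu_E+\sum_{j\ge j_0}2^{-j-1}\int Y_jd\mu_E\le2^{-j_0}\big(-\tfrac12j_0^3+j_0^2\big)<0 .$$
So for a.e. $\xi$ we can fix $j_0$ with $\Gamma<0$.

Let $z\in E$, and let $N$ be the largest multiple of $2^{j_0}$ with $t_N<n$. Cut $[0,n)$ at $0$, at $t_N$, and according to the binary expansion of $N$, with the longest block first. By \eqref{cuts} and Lemma \ref{tau}(1),
$$\log\tau(f^n_z)\le\sum_{i<N/2^{j_0}}U_{j_0}(T_E^{i2^{j_0}}z)+\sum_{j\ge j_0}\ \sum_{i<\lfloor N/2^{j+1}\rfloor}Y_j(T_E^{i2^{j+1}}z)+O(\log^2n).$$
Divide by $N$, and apply the ergodic theorem to each sum over $i$. We may exchange the limit with the sum over $j$: by the maximal inequality and Borel--Cantelli, for a.e. $(\xi,z)$ and all large $j$, all the ergodic averages of $Y_j$ are at most $j^3$.

The limit has integral $\Gamma<0$, and $N/n\to\mu(E)$. So the conclusion holds, for some $a>0$, on a subset of $E$ of positive measure. Almost every orbit visits this subset. Cutting at that visit by \eqref{cuts} gives the conclusion for a.e. $z$.
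\end{proof}

\subsection{Decay in the mean}

\begin{prop}\label{mean}
Assume that $(X,T,\mu)$ is a Gibbs driver, and that the initial scale estimate holds. Then for $\PP$-a.e. $\xi$, $\int\tau(f^n_z)\,d\mu(z)$ decays exponentially in $n$.
\end{prop}
\begin{proof}
Write $\tau_\omega$ for $\tau_{\pi\omega}$. There is an integer $L$ such that for $|I|\le n$,
\begin{equation}\label{distortion}
\tau_{\omega'}(I)\le C\tau_\omega(I)\quad\text{if $\omega,\omega'$ agree on the $Ln$-neighborhood of }I.
\end{equation}
Indeed, the two compositions are $e^{Cn-cLn}$-close in $C^1$, so Lemma \ref{tau}(3) applies. The range of dependence in \eqref{distortion} is longer than $I$ itself. To make this harmless, we follow blocks of length $2^j$ inside much longer windows, of length $4^j$.

\medskip\noindent\textbf{Step 1: Partition functions.}
Let $j_0$ be large, $a:=j_0^32^{-j_0}$, and $s:=j_0^{-3}$. Let $j\ge j_0$. For each word $w$ on $[0,4^j)$ fix $\omega^w\in[w]$, and put $z^w:=\pi\omega^w$. Divide $[0,4^j)$ into \emph{blocks} of length $2^j$. All blocks except for the first $L$ and the last $L$ are called \emph{inner}, and so are their times.

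Let $\mathcal R(w)$ be the set of inner times which are not $(j^2+3)$-fresh, for $z^w$, in the interval of inner times. Put $\mathcal D(w):=\varnothing$ if $j=j_0$. For $j>j_0$, let $\mathcal D(w)$ be the union of $\mathcal R(w)$ with the translated sets $\mathcal D(w^1),\dots,\mathcal D(w^4)$ of the four quarters of $w$. At inner times, the orbits of $z^w$ and of $\pi\omega$ are $Ce^{-c2^j}$-close for every $\omega\in[w]$. So for each such $\omega$, all times in $\mathcal D(w)$ are $j_0$-repeated in the sense of Lemma \ref{recur}.

Define, with $I$ ranging over subintervals, possibly empty,
$$\Theta_w(B):=\max_{I\subset B}\tau_{\omega^w}(I)\,e^{a|I\setminus\mathcal D(w)|},\qquad\Phi(w):=\prod_{B\text{ inner}}\Theta_w(B),\qquad Z_j:=\sum_{|w|=4^j}\nu[w]\,\Phi(w)^s .$$
Note that $1\le\Theta_w(B)\le Ce^{a|B|}$.

\medskip\noindent\textbf{Step 2: The first scale.}
Let $\Theta(\omega):=\max_{I\subset[0,2^{j_0})}\tau_\omega(I)e^{a|I|}$. Since $sa2^{j_0}=1$, we have $1\le\Theta^s\le3$. The intervals with $|I|<\eta2^{j_0}$ contribute at most $C^se^\eta$ to $\Theta^s$. By the initial scale estimate, the other intervals contribute at most $1$, with probability tending to $1$. Hence $\Theta^s\to1$ in $\PP\times\nu$-probability as $j_0\to\infty$.

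Split the blocks into $L':=2L+2$ arithmetic progressions. By H\"older's inequality, \eqref{distortion}, and $\psi$-mixing,
$$Z_{j_0}\le\Big((1+o(1))\int\Theta^{sL'}d\nu\Big)^{2^{j_0}/L'}.$$
So $2^{-j_0}\log Z_{j_0}\to0$ in $\PP$-probability.

\medskip\noindent\textbf{Step 3: The induction.}
We claim that for $j>j_0$, with probability at least $1-2^{-j}$,
\begin{equation}\label{induction}
Z_j\le Ce^{Csj^22^j}Z_{j-1}^4 .
\end{equation}
Fix $w$ and an inner block $B$, with halves $B',B''$. Let $t'$ be the last time in $B'\setminus\mathcal R(w)$, and let $J'$ be the part of $B'$ before $t'$. Let $t''$ be the first time in $B''\setminus\mathcal R(w)$, and let $J''$ be the part of $B''$ after $t''$. If $t'$ or $t''$ does not exist, the corresponding interval is empty. All times of $B$ outside $J'\cup J''\cup\{t',t''\}$ lie in $\mathcal D(w)$.

Let $\mathcal S(w)$ be the set of private variables of the times $t',t''$ of all inner blocks, and put $\Psi(w):=\prod_B\Theta_w(J')\Theta_w(J'')$. Then $\Psi(w)$ does not depend on the variables in $\mathcal S(w)$, and each of these variables affects only one factor of $\Phi(w)$. Bound the maximum in $\Theta_w(B)$ by a sum. Apply \eqref{J} at those of $t',t''$ which lie in $I$, and Lemma \ref{tau}(1) to the piece between them. This gives
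$$\E_{\mathcal S(w)}\Phi(w)\le e^{Cj^22^j}\Psi(w).$$
For each possible value $\mathcal S$ of $\mathcal S(w)$, consider
$$Y_{\mathcal S}:=\sum_{\mathcal S(w)=\mathcal S}\nu[w]\Phi(w)^s\Big/\sum_{\mathcal S(w)=\mathcal S}\nu[w]\Psi(w)^s .$$
It is an average of the numbers $(\Phi/\Psi)^s$, with weights which do not depend on the variables in $\mathcal S$. By Jensen's inequality, $\E Y_{\mathcal S}^{1/s}\le e^{Cj^22^j}$. There are at most $e^{Cj^22^j}$ values of $\mathcal S$, because $|\mathcal S|\le2^{j+1}$ and $\#\mathcal W_{j^2+3}\le e^{Cj^2}$. So with probability at least $1-2^{-j}$, all the $Y_{\mathcal S}$ are at most $e^{Csj^22^j}$.

Next, all but $8L$ of the half-blocks are inner blocks of a quarter $w^i$. For these, \eqref{distortion} gives $\Theta_w(J')\le C\Theta_{w^i}(B')$, and likewise for $J''$. Each of the others contributes at most $Ce^{a2^j}$. Hence $\Psi(w)\le e^{C2^j}\prod_i\Phi(w^i)$. Since $\nu[w]\le C\prod_i\nu[w^i]$, \eqref{induction} follows.

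Iterating, $4^{-j}\log Z_j\le4^{-j_0}\log Z_{j_0}+O(2^{-j_0}/j_0)$. Put $\delta:=1/(40L')$, and recall that $sa=2^{-j_0}$. By Step 2, with probability tending to $1$ as $j_0\to\infty$,
\begin{equation}\label{pressure}
Z_j\le e^{\delta sa4^j}\quad\text{for all }j\ge j_0 .
\end{equation}
So for a.e. $\xi$ we can fix $j_0$ which satisfies \eqref{pressure}, and is large enough for Lemma \ref{recur}(2) with this $\delta$.

\medskip\noindent\textbf{Step 4: Conclusion.}
Let $2^{j-1}<n\le2^j$ with $j$ large, and let $P_n$ be the measure of the event $\{\tau_\omega([0,n))>e^{-an/2}\}$. Enlarge this event to the union of the cylinders on $[-L2^j,(L+1)2^j)$ which meet it. Choose $N:=\lfloor2^j/(2L')\rfloor$ inner blocks with spacing $L'$. By $\psi$-mixing, the translates of the enlarged event to these blocks all occur with probability at least $(P_n/2)^N$.

Suppose that they all occur, and that $|\mathcal D(w)|\le\delta4^j$. Since $nN\ge8\delta4^j$, \eqref{distortion} gives
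$$\Phi(w)\ge C^{-N}e^{anN/2-a\delta4^j}\ge e^{2\delta a4^j}.$$
By \eqref{pressure}, Markov's inequality, and Lemma \ref{recur}(2),
$$(P_n/2)^N\le e^{-\delta sa4^j}+2e^{-c\delta4^j}.$$
So $P_n$ is exponentially small in $n$. Since $\tau\le C$, we are done.
\end{proof}

\section{Mixing, and estimates from every initial condition}

\begin{proof}[Proof of Theorems \ref{thmA} and \ref{thmB}]
The initial scale estimate holds by Proposition \ref{initG} or \ref{initD}. Hence for a.e. $(\xi,z)$, $\tau(f^n_z)$ decays exponentially, at a rate independent of $z$. In Theorem \ref{thmB} this is Proposition \ref{quenched}. In Theorem \ref{thmA} it follows from Proposition \ref{mean} and Borel--Cantelli.

\medskip\noindent\textbf{Items (1) and (2).}
Mollifying the observables in Lemma \ref{tau}(2), we get $c_\eta\in(0,1)$ such that
\begin{equation}\label{holderCor}
\Big|\int\varphi\cdot\psi\circ g-\int\varphi\int\psi\Big|\le C\tau(g)^{c_\eta}\|\varphi\|_{C^\eta}\|\psi\|_{C^\eta}.
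\end{equation}
This gives the mixing in (1). By Lemma \ref{tau}(4) and Borel--Cantelli, $|Df^n_zv|$ grows at a definite exponential rate for a.e. $(z,v)$. This gives the exponent.

From now on the driver is a Gibbs driver. Apply \eqref{holderCor} to $\Phi(z,\cdot)$ and $\Psi(T^nz,\cdot)$, and integrate in $z$. By Proposition \ref{mean}, the correlation in \eqref{annealed} is exponentially close to the correlation, under $T^n$, of the fiber averages of $\Phi$ and $\Psi$. These averages lift to H\"older functions on $\Sigma$, so their correlation is exponentially small. This gives (2).

\medskip\noindent\textbf{Items (3) and (4).}
Fix a rational $b>0$; constants may now depend on it. Let $\mathcal G_n:=\{z:\tau_z([1,n))\le e^{-bn}\}$. For $v\in T^1M$, $x\in M$, and $\varphi$ with mean zero and Lipschitz norm at most $1$, let $u$ be one of the functions
$$\mathbf 1_{\mathcal G_n}(z)\,\mathbf 1\big\{|Df^n_zv|^{d-1}\le e^{bn/4}\big\},\qquad\mathbf 1_{\mathcal G_n}(z)\,\varphi(f^n_zx).$$
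Let $k:=\lfloor b'n\rfloor$, with $b'>0$ small. Suppose that $0$ is $k$-fresh in $[0,n)$, and resample its private variable. This does not affect $f^{[1,n)}_z$. By Lemma \ref{family}(2), the direction of $Df_zv$ and the point $f_zx$ have densities whose $C^d$ norms are at most $e^{Ck}$. So Lemma \ref{tau}(4) and (2) give $|\E_0u(z)|\le e^{Ck}e^{-bn/2}\le e^{-bn/4}$.

By Lemma \ref{recur}(1), freshness fails on a set of measure at most $Cne^{-ck}$. Thus the expectation of $\int u\,d\mu$ over the variables of level $k$ is exponentially small in $n$.

Changing one variable $\xi_{k,w}$ changes $\int u\,d\mu$ by at most $2n\mu(B(w,2^{1-k}))$. By Lemma \ref{recur}(1) and the bounded overlap of these balls, the squares of these numbers sum to at most $Cn^2e^{-ck}$. The bounded differences inequality \cite{McD} gives $b_1>0$ such that for large $n$,
$$\PP\Big(\Big|\int u\,d\mu\Big|>e^{-b_1n}\Big)\le\exp(-e^{b_1n}).$$
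Let $v$ and $x$ range in $e^{-C'n}$-nets, with $C'$ large. Let $\varphi$ range in an $e^{-b_1n/(2d)}$-net for the uniform norm, which has at most $\exp(Cne^{b_1n/2})$ elements. By Borel--Cantelli, almost surely and for all large $n$, $|\int u\,d\mu|\le e^{-b_1n}$ for all these choices. Passing to the nearest point of the net changes $|Df^n_zv|$ by a factor of at most $2$, and changes $\varphi(f^n_zx)$ by an exponentially small amount.

Almost surely this holds for every rational $b$. By Proposition \ref{mean} we can choose $b$ for which $\mu(X\setminus\mathcal G_n)$ is exponentially small. This proves (4) for Lipschitz functions, and hence for H\"older functions. It also gives $\chi,b_2>0$ such that for large $n$,
$$\sup_{v\in T^1M}\mu\{z:|Df^n_zv|\le e^{\chi n}\}\le e^{-b_2n}.$$
Since $|Df^n_zv|\ge e^{-Cn}$, the integral in \eqref{azuma} is at most $e^{-\beta\chi n}+e^{C\beta n-b_2n}$. This proves (3).
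\end{proof}

\appendix

\section{Recurrence for Gibbs drivers}

Given $z$, call a time $t$ \emph{$j_0$-repeated} if $\dist(T^tz,T^{t+u}z)\le2^{-j^2}$ for some $j>j_0$ and some $0<|u|\le4^j$.

\begin{lemma}\label{recur}
Let $(X,T,\mu)$ be a Gibbs driver.
\begin{enumerate}
\item $\mu(B(z_0,\rho))\le C\rho^c$ and $\mu\{z:\dist(T^uz,z)\le\rho\}\le C\rho^c$, for all $z_0$, $\rho>0$, and $u\ne0$.
\item Let $\delta>0$, and let $j_0$ be large enough in terms of $\delta$. The set of $z$ for which at least $\delta n$ times in $[0,n)$ are $j_0$-repeated has measure at most $2e^{-c\delta n}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose $\rho_0$ and $L_0$ such that the $\pi$-images of the cylinders on $[-L_0,L_0]$ have diameter at most $\rho_0$, and two of them are more than $3\rho_0$ apart. Let $\mathcal A(t,u)$ be the event that the images of the cylinders containing $S^t\omega$ and $S^{t+u}\omega$ are within $\rho_0$ of each other.

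Let $L_1$ be large and $u\le-L_1$. The coordinates up to $t-L_1+L_0$ determine the second image. One of the two special cylinders has its image more than $\rho_0$ away from it. By $\psi$-mixing, the conditional probability of $\mathcal A(t,u)$ given these coordinates is therefore at most some $\lambda<1$. The case $u\ge L_1$ is symmetric. By successive conditioning,
\begin{equation}\label{successive}
\nu\Big(\bigcap_{i\le N}\mathcal A(t_i,u_i)\Big)\le\lambda^N
\end{equation}
whenever the $t_i$ are $L_1$-separated, $|u_i|\ge L_1$, and all the $u_i$ have the same sign.

Suppose that $\dist(T^tz,T^{t+u}z)\le\rho$, where $z=\pi\omega$ and $\rho$ is small. If $|u|<L_1$, then since $T$ is Lipschitz we may replace $u$ by $|u|L_1$, and $\rho$ by $C\rho$. Using the Lipschitz property again, $\mathcal A(t+iL_1,u)$ occurs for all $0\le i<c\log(1/\rho)$. With \eqref{successive}, this proves the second claim in (1). The first is proved in the same way, with the orbit of $z_0$ as the target.

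For (2), a time $t$ which is repeated with the data $(j,u)$ gives $\ell_j:=\lfloor cj^2\rfloor$ such events, at times in $[t,t+\ell_jL_1)$. Cover the repeated times in $[0,n)$ greedily, from left to right, by disjoint intervals of this kind. For one of the two signs, the corresponding intervals satisfy $\sum\ell_j\ge\delta n/(2L_1)$. Summing \eqref{successive} over all such families, the measure in question is at most
$$2\lambda^{\delta n/(4L_1)}\Big(1+\sum_{j>j_0}2\cdot4^j\lambda^{\ell_j/2}\Big)^n.$$
The sum over $j$ tends to $0$ as $j_0\to\infty$.
\end{proof}

\section{Random signed sums}

\begin{lemma}\label{sums}
Let $u_1,\dots,u_J$ be independent vectors in $\R^{2d}$ with $|u_i|\le\Lambda$, where $\Lambda\ge1$. Suppose that each has a density bounded by $C_0$, with support of diameter at most $C_0$. Then, with probability at least $1-C(J\Lambda)^{4d}e^{-cJ}$, every point of the unit ball is within $1/\Lambda$ of a sum $\sum\varepsilon_iu_i$ with $\varepsilon_i\in\{0,\pm1\}$. The constants depend only on $C_0$ and $d$.
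\end{lemma}
\begin{proof}
By scaling, choose a smooth even $\psi$ supported in $B(0,1/\Lambda)$, such that $\widehat\psi\ge0$, $\widehat\psi\ge c$ on the unit ball, and $\int\widehat\psi\le C\Lambda^{2d}$. Here $\widehat\psi(\zeta)=\int\psi(y)e^{-i\zeta\cdot y}dy$. Let the $\varepsilon_i$ be independent, equal to $0$ with probability $\frac12$, and to each of $\pm1$ with probability $\frac14$. For $|y|\le1$, the mean of $\psi(\sum\varepsilon_iu_i-y)$ over the $\varepsilon_i$ is a positive constant times
$$\int\widehat\psi(\zeta)\cos(\zeta\cdot y)\prod_i\cos^2(u_i\cdot\zeta/2)\,d\zeta .$$
On $|\zeta|\le1$ the integrand is non-negative, and on $|\zeta|\le1/(J\Lambda)$ it is at least $c$. So this part of the integral is at least $c(J\Lambda)^{-2d}$.

For $|\zeta|>1$, the assumption on the densities gives $\E\cos^2(u_i\cdot\zeta/2)\le e^{-c}$. So the remaining part is bounded, uniformly in $y$, by a random variable whose mean is at most $C\Lambda^{2d}e^{-cJ}$. By Markov's inequality, with the stated probability the integral is positive for all $|y|\le1$. Then for each such $y$, some sum lies within $1/\Lambda$ of $y$.
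\end{proof}

\end{document}
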